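\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wh}{\widehat}

\title{An Adamjan--Arov--Kre\u{\i}n Theorem for Finite Hankel Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An infinite Hankel matrix can be approximated by Hankel matrices of rank $k$
as well as by arbitrary matrices of rank $k$. We investigate how much of this
survives for finite matrices. We prove that every $n\times n$ Hankel matrix
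$H$ lies within $O((k+1)^4\log 2n)\,\sigma_{k+1}(H)$ of a Hankel matrix of
rank at most $k$, and we show that a factor linear in $k$ cannot be avoided.
The estimate needs no positivity, spectral gap or separation of frequencies,
and it extends to all Schatten $p$--norms. We also give a polynomial-time
algorithm which fits $k$ exponentials to an arbitrary sequence with least
squares error within a factor $O(\sqrt{k\log 2k})$ of the optimum. The main
tool is the maximal volume perturbation argument for CUR decompositions.
\end{abstract}

\noindent\textbf{Key words.} Hankel Matrix, Structured Low-Rank
Approximation, AAK Theory, Exponential Sums, Maximal Volume, CUR Decomposition

\smallskip
\noindent\textbf{AMS subject classifications.} 15B05, 41A20, 47B35, 65F55

\section{Introduction}

Hankel matrices of low rank describe short sums of exponentials and linear
systems of small order. Approximating a given Hankel matrix by one of them is
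therefore a basic task in signal processing \cite{Cadzow}, model reduction
\cite{Glover}, function approximation \cite{BM}, and system identification
(see \cite{CFP,Markovsky} for surveys). The truncated Singular Value
Decomposition (SVD) does not solve it, because truncation destroys the Hankel
structure.

For infinite matrices, Adamjan, Arov and Kre\u{\i}n (AAK) proved in 1971 that
keeping the structure costs nothing \cite{AAK}. For finite matrices, which are
what one measures, their equality already fails for rank one
\cite{Antoulas,KPP}. This leaves the question of whether it holds
approximately: \emph{if a finite Hankel matrix is close to some matrix of rank
$k$, is it comparably close to a Hankel matrix of rank $k$?} The widely used
method of Beylkin and Monz\'on \cite{BM} relies on numerical evidence of this
kind (see also \cite{ACH}). The structure-preserving bounds known to us
require positive semi-definiteness, and they do not retain both the rank and
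a purely relative error \cite{KLMMS,KMS}.

\subsection{Contributions}

We answer this question for square matrices, up to the exponent of $k$ and one
logarithm. Our starting point is the perturbation analysis of CUR
decompositions by Hamm and Huang \cite{HH}. In their estimates, noise on the
selected rows reaches the other rows through the factor $CU^\dagger$. This
factor depends on the column space and not on the singular values, and it is
bounded when the selection has maximal volume. We apply this principle to the
Vandermonde-type matrix of rational interpolation, whose condition number can
be arbitrarily large. It reduces a rational approximation problem on any
number of nodes to problems on $2k+2$ nodes, each of which is solved by one
singular vector.

The resulting estimates have the following features:
\begin{itemize}
\item They hold for all square complex Hankel or Toeplitz matrices, with rank
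at most $k$ and no additive error term (Theorem \ref{THM:AAK}),
\item One approximant serves for all unitarily invariant norms
(Corollary \ref{COR:Norms}),
\item Polynomial growth in $k$ is necessary, so no constant-factor version of
the AAK theorem holds for finite matrices (Theorem \ref{THM:Lower}),
\item A nearly as good approximant can be computed with a number of operations
nearly linear in $n$ and polynomial in $k$ (Theorem \ref{THM:Alg}),
\item The same algorithm solves least squares fitting by $k$ exponentials
within a factor independent of the number of samples (Theorem \ref{THM:LS}).
\end{itemize}

\subsection{Modelling Noise}

Any Hankel matrix can be written as $H=A+E$ with $\rank(A)\le k$ and
$\|E\|_2=\sigma_{k+1}(H)$. Here neither $A$ nor $E$ need be Hankel, and we
assume nothing else about them. In particular, $\sigma_k(A)$ may be smaller
than $\|E\|_2$. This is typical for samples of smooth functions, whose Hankel
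singular values decay without a gap. It also occurs when frequencies cluster.
The individual exponentials cannot then be identified, so we measure error in
the matrix or in the sequence.

\subsection{Notations}

The letter $c$ denotes an absolute constant which may change from line to
line, and logarithms are natural. We write $\cP_j$ for the complex polynomials
of degree at most $j$, identified with their coefficient vectors and given the
Euclidean norm. The set of $m$--th roots of unity is $Z_m$.

Singular values are in descending order, and $A_k$ is a truncated SVD of $A$
of order $k$. The spectral norm is $\|A\|_2$, and the Schatten $p$--norm is
$\|A\|_{S_p}$. For matrices, $\|\cdot\|$ is any unitarily invariant norm which
agrees with $\|\cdot\|_2$ on matrices of rank one. For a row vector $a$ and
$X\succeq0$, we set $\|a\|_X=(aXa^*)^{1/2}$. The condition number of
$X\succ0$ is $\kappa(X)$.

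\subsection{Layout}

Section \ref{SEC:Hankel} translates Hankel matrices into rational functions,
and Section \ref{SEC:Setup} sets up the perturbation problem. The main results
are in Section \ref{SEC:Main}. Section \ref{SEC:MaxVol} contains the maximal
volume argument and a comparison with the literature. Lemmas and proofs occupy
Sections \ref{SEC:Lemmas}--\ref{SEC:Proofs}, the lower bound is in Section
\ref{SEC:Lower}, and Section \ref{SEC:Conclusion} concludes. Appendix
\ref{APP:Split} proves an estimate for polynomials, and Appendix
\ref{APP:Table} tabulates the bounds.

\section{Hankel Matrices and Rational Functions}\label{SEC:Hankel}

We recall the classical result for comparison; our proofs do not use it.

\begin{theorem}[\cite{AAK}]
If $H=(h_{i+j})_{i,j\geq0}$ is bounded on $\ell_2$, then there is a Hankel
operator $\wh H$ of rank at most $k$ with $\|H-\wh H\|_2=\sigma_{k+1}(H)$.
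\end{theorem}

One cannot pass to finite matrices by padding with zeros. The $n\times n$
matrix of ones has rank one, but its padded version has $2n-1$ singular values
of size at least $1/2$. We use a periodic description instead.

Given $h=(h_0,\dots,h_{m-1})\in\C^m$, define a linear functional on
$\cP_{m-1}$ and a function on $Z_m$ by
\[
\ell_h(z^t)=h_t,\qquad \phi_h(\zeta)=\sum_{t=0}^{m-1}h_t\zeta^{m-1-t}.
\]
The map $h\mapsto\phi_h$ is a bijection, and Fourier inversion gives
\begin{equation}\label{EQ:Fourier}
\ell_h(f)=\frac1m\sum_{\zeta\in Z_m}\zeta f(\zeta)\phi_h(\zeta),\qquad
\|h\|_2^2=\frac1m\sum_{\zeta\in Z_m}|\phi_h(\zeta)|^2 .
\end{equation}
If $m=2n$, we let $H(h)=(h_{i+j})_{i,j=0}^{n-1}$, which does not involve
$h_{2n-1}$. Thus $q^TH(h)f=\ell_h(fq)$ for $f,q\in\cP_{n-1}$.

Let $\cE_k\subset\C^m$ be the closed set of sequences for which some nonzero
$g\in\cP_k$ satisfies
\begin{equation}\label{EQ:Rec}
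\sum_{j=0}^kg_jh_{t+j}=0,\qquad 0\le t\le m-1-k.
\end{equation}
It contains every exponential sum $h_t=\sum_{j=1}^k\alpha_j\lambda_j^t$.
Conversely, if $g$ has $k$ distinct roots, then every solution of
\eqref{EQ:Rec} is such a sum.

\begin{proposition}\label{PROP:Dict}
Let $h\in\C^m$, $k<m$, and $0\ne g\in\cP_k$.
\begin{enumerate}
\item[(i)] The recurrence \eqref{EQ:Rec} holds if and only if $g\phi_h=p$ on
$Z_m$ for some $p\in\cP_{k-1}$.
\item[(ii)] If $m=2n$, then $\|H(h)\|_2\le\max_{Z_m}|\phi_h|$.
\item[(iii)] If $m=2n$, $k<n$, and $g\phi_h=p$ on $Z_m$ for some $p\in\cP_k$,
then $\rank H(h)\le k$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\sum_{\zeta\in Z_m}\zeta f(\zeta)=0$ for $f\in\cP_{m-2}$. By
\eqref{EQ:Fourier}, the recurrence says that $g\phi_h$ annihilates
$\cP_{m-1-k}$ under the pairing $\sum_\zeta\zeta u(\zeta)f(\zeta)$. The
annihilator has dimension $k$ and contains $\cP_{k-1}$, which proves (i).
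Part (ii) follows from \eqref{EQ:Fourier}, Cauchy--Schwarz and Parseval's
identity. For (iii), let $f\in\cP_{n-1-k}$ and $q\in\cP_{n-1}$. Then
$\ell_h(gfq)=\frac1m\sum_\zeta\zeta(pfq)(\zeta)=0$. So the nullspace of $H(h)$
contains $g\cP_{n-1-k}$, which has dimension $n-k$.
\end{proof}

\section{Perturbations of Rational Functions}\label{SEC:Setup}

By Proposition \ref{PROP:Dict}, our task is to approximate a function $\phi$
on $Z_m$ by a quotient $p/g$. Let
$v=(g,p)\in\cP_k\times\cP_{k'}\cong\C^d$, where $d=k+k'+2$. Define row vectors
$a_\zeta$ and $b_\zeta$ by
\[
a_\zeta v=\phi(\zeta)g(\zeta)-p(\zeta),\qquad b_\zeta v=g(\zeta).
\]
The error at $\zeta$ is $|a_\zeta v|/|b_\zeta v|$. It is not enough to make
the linear residual $a_\zeta v$ small, since the denominator may vary over
many orders of magnitude.

We therefore replace the vector $v$ by a covariance matrix. Given tolerances
$\delta=(\delta_\zeta)$, we call a nonzero $X\succeq0$
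\emph{$\delta$--admissible} if
\[
\|a_\zeta\|_X\le\delta_\zeta\|b_\zeta\|_X\qquad\text{for all }\zeta\in Z_m .
\]
A scalar $\delta$ stands for constant tolerances. For $X\succ0$, we put
\[
e_\zeta(X)=\frac{\|a_\zeta\|_X}{\|b_\zeta\|_X},\qquad
F_2(X)=\sum_{\zeta\in Z_m}e_\zeta(X)^2,\qquad
F_\infty(X)=\max_{\zeta\in Z_m}e_\zeta(X)^2 .
\]

\subsection{Assumptions}

Whenever this notation is used, we assume that $k'\in\{k-1,k\}$, $k'\ge0$, and
$m\ge d$. We take $k'=k$ for Hankel matrices and $k'=k-1$ for sequences. Since
all our statements are homogeneous, we also normalize $\max_{Z_m}|\phi|=1$.
Algorithms are counted in exact arithmetic, with square roots, roots of unity
and Gaussian samples at unit cost.

\section{Main Results}\label{SEC:Main}

\subsection{Estimates for Rank $k$ Hankel Approximations}\label{SEC:Exist}

We begin with the finite analogue of the AAK theorem.

\begin{theorem}\label{THM:AAK}
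Let $H\in\C^{n\times n}$ be a Hankel matrix and $0\le k<n$. There is a Hankel
matrix $\wh H$ with $\rank(\wh H)\le k$ such that
\[
\|H-\wh H\|_2\le c\,(k+1)^4\log(2n)\,\sigma_{k+1}(H).
\]
\end{theorem}

No matrix of rank $k$ has error below $\sigma_{k+1}(H)$, so the theorem
bounds the price of keeping the structure. The singular values
$\sigma_1(H),\dots,\sigma_k(H)$ do not enter the bound.

\begin{corollary}\label{COR:Norms}
The matrix $\wh H$ of Theorem \ref{THM:AAK} satisfies, for $1\le p\le\infty$,
\[
\|H-\wh H\|_{S_p}\le\|H-H_k\|_{S_p}+c\,(k+1)^{4+1/p}\log(2n)\,\sigma_{k+1}(H).
\]
Moreover, if $H=A+E$ with $\rank(A)\le k$, then in every unitarily invariant
norm,
\[
\|H-\wh H\|\le c\,(k+1)^5\log(2n)\,\|E\|.
\]
\end{corollary}

\begin{remark}
Reversing the order of the columns gives the same results for Toeplitz
matrices. The matrix $\wh H$ may be complex even when $H$ is real. In that
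case its real part is a real Hankel matrix of rank at most $2k$ with no larger
error.
\end{remark}

\subsection{Estimates for Computed Approximations}\label{SEC:Computed}

The algorithm takes as input $\phi=\phi_h$, an objective
$F\in\{F_2,F_\infty\}$, and a number of steps $N$.
\begin{enumerate}
\item Set $Q_0=I$. For $t=0,\dots,N-1$, let $X_t=Q_t^{-1}$ and
\begin{equation}\label{EQ:Iter}
Q_{t+1}=Q_t+\frac1{F(X_t)}\sum_{\zeta\in I_t}
\frac{a_\zeta^*a_\zeta}{\|b_\zeta\|_{X_t}^2}.
\end{equation}
Here $I_t=Z_m$ if $F=F_2$. If $F=F_\infty$, then $I_t$ consists of one node
maximizing $e_\zeta(X_t)$.
\item Let $X$ be the iterate with the least value of $F$. Draw a centered,
circularly symmetric complex Gaussian vector $v=(g,p)$ with covariance $X$.
\item Return the sequence $\wh h$ with $\phi_{\wh h}=p/g$ on $Z_m$.
\end{enumerate}

\begin{theorem}\label{THM:Alg}
Let $H\in\C^{n\times n}$ be Hankel, $1\le k<n$, and $0<\eta<1$. With
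$F=F_\infty$ and a suitable $N=O(k^2\log n+k\log(1/\eta))$, the algorithm
returns a Hankel matrix $\wh H=H(\wh h)$ of rank at most $k$ in $O(nk^2N)$
operations. With probability at least $1/2$,
\[
\|H-\wh H\|_2\le c\,k^{9/2}\log(2n)\,\sigma_{k+1}(H)+\eta\|H\|_2 .
\]
\end{theorem}

For least squares the factor is much smaller, and it does not depend on the
length of the data.

\begin{theorem}\label{THM:LS}
Let $h\in\C^m$, $1\le k<m/2$, and $0<\eta<1$. With $F=F_2$ and a suitable
$N=O(k^2\log m+k\log(1/\eta))$, the algorithm returns a sum $\wh h$ of at most
$k$ exponentials in $O(mk^2N)$ operations. With probability at least $1/2$,
\[
\|h-\wh h\|_2\le c\sqrt{k\log(2k)}\;\min_{x\in\cE_k}\|h-x\|_2+\eta\|h\|_2 .
\]
\end{theorem}

\begin{remark}
The algorithm does not need to know the noise level. Repeating the last two
steps and keeping the best residual $\phi-p/g$ makes the failure probability
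exponentially small.
\end{remark}

\section{From $2k+2$ Nodes to All Nodes: The Maximal Volume Argument}
\label{SEC:MaxVol}

\subsection{Properties of Maximal Volume Submatrices}

Let $C$ have full column rank $d$, and let $U=C(S,:)$ be a $d\times d$
submatrix with the largest $|\det U|$. By Cramer's rule, the entries of
$CU^{-1}$ have modulus at most one \cite{GOSTZ}. The exact CUR decomposition
$C=(CU^{-1})U$ then gives
\begin{equation}\label{EQ:MaxVol}
\|Cv\|_\infty\le d\,\|Uv\|_\infty\qquad\text{for all }v .
\end{equation}
As in \cite{HH}, the conditioning of $C$ plays no role. In our problem the
noise in each row is proportional to an unknown denominator, so the rows must
be rescaled before the volume is maximized. Duality supplies the scaling.

\begin{proposition}\label{PROP:Skeleton}
Let $\delta\ge0$. Suppose that for every $S\subset Z_m$ with $|S|=d$ there is
a $v\ne0$ such that $|a_sv|\le\delta|b_sv|$ for all $s\in S$. Then there is a
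$\Gamma\delta$--admissible matrix, where $\Gamma=d\sqrt{k+1}$.
\end{proposition}

\begin{proof}
Suppose there is none. The function
$\sum_\zeta w_\zeta(\|a_\zeta\|_X^2-\Gamma^2\delta^2\|b_\zeta\|_X^2)$ is
bilinear in the probability vector $w$ and the matrix $X\succeq0$ of trace
one. Its min-max value is positive. By the minimax theorem, there is a $w$
such that
\[
Q:=\sum_\zeta w_\zeta a_\zeta^*a_\zeta\;\succ\;
\Gamma^2\delta^2\sum_\zeta w_\zeta b_\zeta^*b_\zeta .
\]
Put $X=Q^{-1}$. The right-hand side has rank at most $k+1$, so conjugating by
$X^{1/2}$ and taking traces gives
\begin{equation}\label{EQ:Trace}
\Gamma^2\delta^2\sum_\zeta w_\zeta\|b_\zeta\|_X^2<k+1 .
\end{equation}

Let $C$ be the matrix with rows $a_\zeta/\|b_\zeta\|_X$. It has full column
rank because $Q\succ0$. Let $U=C(S,:)$ have maximal volume. Take the vector
$v$ which the hypothesis provides for this $S$, scaled so that $v^*Qv=1$. By
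Cauchy--Schwarz, $|b_sv|\le\|b_s\|_X$, and hence $\|Uv\|_\infty\le\delta$. Now
\eqref{EQ:MaxVol} gives $|a_\zeta v|\le d\delta\|b_\zeta\|_X$ at every node.
Therefore, by \eqref{EQ:Trace},
\[
1=\sum_\zeta w_\zeta|a_\zeta v|^2
\le d^2\delta^2\sum_\zeta w_\zeta\|b_\zeta\|_X^2
<\frac{d^2(k+1)}{\Gamma^2}=1,
\]
which is a contradiction.
\end{proof}

The next proposition verifies the hypothesis for Hankel matrices. Its proof is
in Section \ref{SEC:Proofs}.

\begin{proposition}\label{PROP:Local}
Let $h\in\C^{2n}$, $0\le k<n$, and $S\subset Z_{2n}$ with $|S|=2k+2$. There
are $g,p\in\cP_k$ with $g\neq0$ such that $|\phi_hg-p|\le\delta|g|$ on $S$,
where
\[
\delta=600(k+1)(5+2\log n)\,\sigma_{k+1}(H(h)).
\]
\end{proposition}

\subsection{Comparison with Previous Results}

The closest result we know is due to Kapralov, Lawrence, Makarov, Musco and
Sheth \cite{KLMMS}. For a positive semi-definite Toeplitz matrix $T$, they
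show that some Toeplitz matrix of rank
$\widetilde O(k\log(1/\eta)/\varepsilon)$ has Frobenius error at most
$(1+\varepsilon)\|T-T_k\|_F+\eta\|T\|_F$. Kapralov, Musco and Sheth \cite{KMS}
approximate a positive semi-definite Hankel matrix within $\eta\|H\|_F$ by a
Hankel matrix of rank $O(\log n\log(1/\eta))$. Corollary \ref{COR:Norms}
removes positivity, the increase in rank and the additive term, and it covers
all unitarily invariant norms. Its multiplicative factor is larger than that
of \cite{KLMMS}. Theorem \ref{THM:Lower} shows that, for general matrices and
rank $k$, the factor has to grow.

Optimal Hankel approximants are characterized for rank one in
\cite{Antoulas,KPP}, and they can be found by algebraic methods for small
sizes \cite{OSS}. Cadzow's iteration \cite{Cadzow} and local optimization
\cite{CFP,Markovsky} have no worst-case approximation factor.

For exponential fitting, the guarantees for matrix pencil methods depend on
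the separation of the frequencies \cite{Moitra}. Without separation, Chen,
Kane, Price and Song \cite{CKPS} and Li, Liu and Moitra \cite{LLM} obtain a
constant factor for real frequencies from few samples, but they return more
than $k$ terms. Theorem \ref{THM:LS} reads all the data, allows damping, and
returns $k$ terms. As far as we know, it is the first polynomial-time
guarantee of order $k$ whose factor is polynomial in $k$.

Several of our ingredients have predecessors. The singular vector in
Proposition \ref{PROP:Local} is a complex form of the eigenvalue step in the
rational Remez algorithm \cite{FNTB}, and it is related to the
Carath\'eodory--Fej\'er method \cite{Trefethen}. The weights in Proposition
\ref{PROP:Skeleton} are of the kind used in the dual of the rational minimax
problem \cite{ZYYZ}. Gaussian rounding is standard for semidefinite
relaxations \cite{LSTZ}. The level counting in Lemma \ref{LEM:Round} follows
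the Kac--Rice formula and the proof of Spijker's lemma in \cite{WT}. Finally,
\eqref{EQ:Iter} combines the reweighting of Sanathanan and Koerner \cite{SK}
with the determinant potential of ellipsoidal rounding \cite{Khachiyan}.

\section{Useful Properties of Admissible Matrices}\label{SEC:Lemmas}

An admissible matrix may have $\|b_\zeta\|_X=0$ at some nodes, which
corresponds to a pole on the grid. The first lemma removes this degeneracy.
Let $\Lambda=(k+1)m^k$. Distinct nodes are at least $4/m$ apart. Hence, for
any set of at most $k+1$ nodes, the moduli of the Lagrange basis polynomials
sum to at most $\Lambda$ on the unit circle.

\begin{lemma}\label{LEM:Reg}
Let $X$ be $\delta$--admissible with $\max_\zeta\delta_\zeta\le\sqrt m$, and
let $0<\varepsilon\le1$. There is an $X'\succ0$ such that
\[
e_\zeta(X')^2\le\delta_\zeta^2+\varepsilon^2\quad\text{for all }\zeta,\qquad
\kappa(X')\le\kappa_\varepsilon:=7m\,(3\Lambda^2/\varepsilon)^4 .
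\]
\end{lemma}

\begin{proof}
Write $X=\sum_jv_jv_j^*$ with $v_j=(g_j,p_j)$, and put
$\beta_\zeta=\|b_\zeta\|_X=\|(g_j(\zeta))_j\|_2$. Admissibility gives
$\|(p_j(\zeta))_j\|_2\le(1+\sqrt m)\beta_\zeta$. So Parseval's identity yields
$\tr X\le5m\max_\zeta\beta_\zeta^2$, and we may scale $X$ so that
$\max_\zeta\beta_\zeta=1$.

Let $T$ consist of $k$ nodes with the smallest $\beta_\zeta$. For
$\zeta\notin T$, interpolating the $g_j$ on $T\cup\{\zeta\}$ shows that
$1\le\Lambda\beta_\zeta$. Let $P\in\cP_{k-1}$ interpolate $\phi$ on $T$, with
$P=0$ if $k=0$, and put $u=(1,P)\in\C^d$. Then $\|u\|_2^2\le2\Lambda^2$ and
$b_\zeta u=1$. Also $a_\zeta u=0$ on $T$, and $|a_\zeta u|\le2\Lambda$
everywhere. Set
\[
X'=X+\gamma^2uu^*+\gamma^4I,\qquad \gamma=\varepsilon/(3\Lambda^2).
\]
Note that $\|a_\zeta\|_2^2\le d\le2\Lambda$. For $\zeta\in T$,
\[
e_\zeta(X')^2\le\frac{\delta_\zeta^2\beta_\zeta^2+d\gamma^4}
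{\beta_\zeta^2+\gamma^2}\le\delta_\zeta^2+d\gamma^2 .
\]
For $\zeta\notin T$,
\[
e_\zeta(X')^2\le\frac{\delta_\zeta^2\beta_\zeta^2+6\Lambda^2\gamma^2}
{\beta_\zeta^2}\le\delta_\zeta^2+6\Lambda^4\gamma^2 .
\]
Both bounds are at most $\delta_\zeta^2+\varepsilon^2$. Finally,
$X'\succeq\gamma^4I$ and $\tr X'\le5m+2\le7m$.
\end{proof}

The second lemma turns a covariance matrix into a single rational function.
The loss is independent of $m$ because the nodes lie on a circle.

\begin{lemma}\label{LEM:Round}
Let $X\succ0$, and let $v=(g,p)$ be a centered, circularly symmetric complex
Gaussian vector with covariance $X$. Each of the following holds with
probability at least $5/8$:
\begin{enumerate}
\item[(i)] $\max_{Z_m}|\phi-p/g|^2\le128^2(k+1)^2d\,F_\infty(X)$,
\item[(ii)] $\sum_{Z_m}|\phi-p/g|^2\le4\bigl(1+2\log(64(k+1))\bigr)F_2(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v=X^{1/2}\xi$ with $\xi$ standard complex Gaussian. The row $b_z$ is
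defined for every $z$ on the unit circle. Put
\[
y(\theta)=\frac{b_{e^{i\theta}}X^{1/2}}{\|b_{e^{i\theta}}\|_X},\qquad
Y(\theta)=|y(\theta)\xi|=\frac{|g(e^{i\theta})|}{\|b_{e^{i\theta}}\|_X}.
\]
Then $y$ is a smooth curve of unit row vectors, $Y$ is Lipschitz, and
$\Pr(Y(\theta)<u)=1-e^{-u^2}$. We first bound $\min_\theta Y$ from below.

Since $\|y\|_2=1$, we can write $y'=i\alpha y+y_\perp$ with $\alpha$ real and
$y_\perp$ orthogonal to $y$. Where $y\xi\ne0$, we have
$Y'=\operatorname{Re}(\overline{y\xi}\,y_\perp\xi)/|y\xi|$. The variable
$y_\perp\xi$ is circularly symmetric and independent of $y\xi$. Therefore
$\E(|Y'|\mid y\xi)=\|y_\perp\|_2/\sqrt\pi$. Let $V_u$ be the total variation
of $\min\{Y,u\}$ over one period. By Fubini's theorem,
\[
\E V_u=L(1-e^{-u^2}),\qquad
L:=\frac1{\sqrt\pi}\int_0^{2\pi}\|y_\perp\|_2\,d\theta .
\]
The solutions of $Y=u$ are the zeros of $|g|^2-u^2\|b\|_X^2$, a trigonometric
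polynomial of degree at most $k$. So a nonconstant $Y$ takes each value at
most $2k$ times. Integrating over the levels gives $V_1\le2k$, whence
$L\le4k$ and $\E V_{2u}\le16ku^2$.

If $Y(0)\ge2u$ and $\min Y\le u$, then $V_{2u}\ge2u$. Markov's inequality
gives
\begin{equation}\label{EQ:Min}
\Pr(\min Y\le u)\le4u^2+8ku\le\frac18\qquad\text{for }u=\frac1{64(k+1)}.
\end{equation}
Fix this $u$. With probability at least $3/4$ we have $\|\xi\|_2^2\le4d$, and
then $|a_\zeta v|\le2\sqrt d\,\|a_\zeta\|_X$ for all $\zeta$. Together with
\eqref{EQ:Min}, this proves (i).

For (ii), fix $\zeta=e^{i\theta}$ and write $a_\zeta v=\alpha\,b_\zeta v+\nu$,
where $\alpha\in\C$ and $\nu$ is centered and independent of $b_\zeta v$. Then
$|\alpha|^2+\E|\nu|^2/\|b_\zeta\|_X^2=e_\zeta(X)^2$. Also
$\E\,Y(\theta)^{-2}\mathbf 1_{Y(\theta)>u}
=\int_{u^2}^\infty e^{-t}\,dt/t\le1+2\log(1/u)$. It follows that
\[
\E\left[\frac{|a_\zeta v|^2}{|b_\zeta v|^2}\,\mathbf 1_{Y(\theta)>u}\right]
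\le\bigl(1+2\log(1/u)\bigr)\,e_\zeta(X)^2 .
\]
Sum over $\zeta$, and apply Markov's inequality and \eqref{EQ:Min}.
\end{proof}

The third lemma shows that the iteration competes with every covariance
matrix of moderate condition number.

\begin{lemma}\label{LEM:Iter}
Let $X'\succ0$ and $N>6d\log\kappa(X')$. Then the iterates of \eqref{EQ:Iter}
satisfy $\min_{t<N}F(X_t)\le2d\,F(X')$.
\end{lemma}

\begin{proof}
Each $a_\zeta$ is nonzero, so $F(X_t)>0$. Let $D_t=Q_{t+1}-Q_t\succeq0$. By
construction $\tr(X_tD_t)=1$, and hence $\det Q_{t+1}\ge2\det Q_t$. Since
$X'\preceq\tr(Q_tX')\,X_t$, we also have
\[
\tr(D_tX')=\frac1{F(X_t)}\sum_{\zeta\in I_t}e_\zeta(X')^2\,
\frac{\|b_\zeta\|_{X'}^2}{\|b_\zeta\|_{X_t}^2}
\le\frac{F(X')}{F(X_t)}\,\tr(Q_tX').
\]
Suppose that $F(X_t)>2dF(X')$ for all $t<N$. The arithmetic--geometric mean
inequality gives
\[
d\,2^{N/d}\lambda_{\min}(X')\le\tr(Q_NX')\le e^{N/(2d)}\,d\,\lambda_{\max}(X').
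\]
As $\log2-\frac12>\frac16$, this contradicts the choice of $N$.
\end{proof}

\section{Preliminaries from Matrix Theory and Polynomials}\label{SEC:Prelim}

We use three standard facts, all of which can be found in \cite{HJ}.
\begin{itemize}
\item (Takagi) If $B=B^T$ is complex and $\sigma$ is a singular value of $B$,
then $Bx=\sigma\bar x$ for some $x\ne0$.
\item For all matrices of compatible sizes,
$\sigma_j(T_2^THT_1)\le\|T_1\|_2\|T_2\|_2\,\sigma_j(H)$.
\item (Mirsky) If $\rank(A)\le k$, then $\|H-H_k\|\le\|H-A\|$ in every
unitarily invariant norm.
\end{itemize}

We also need to split the nodes outside $S$ into two well-balanced halves.
For $S\subset Z_{2n}$ with $|S|=2k+2$, let
\[
\omega(z)=\prod_{s\in S}(z-s),\qquad
\|g\|_S^2=\sum_{s\in S}\frac{|g(s)|^2}{|\omega'(s)|}\quad(g\in\cP_k).
\]
Going around the circle, assign the points of $Z_{2n}\setminus S$ alternately
to two sets. Let $u_1$ and $u_2$ be the monic polynomials with these sets as
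zeros. Both have degree $n-k-1$, and $\omega u_1u_2=z^{2n}-1$.

\begin{proposition}\label{PROP:Split}
For $j=1,2$ and all $g\in\cP_k$,
\[
\|u_jg\|_2^2\le600(k+1)(5+2\log n)\,\|g\|_S^2 .
\]
\end{proposition}

\begin{proof}
See Appendix \ref{APP:Split}.
\end{proof}

\section{Proofs}\label{SEC:Proofs}

\subsection{Proofs for Section \ref{SEC:MaxVol}}

\begin{proof}[Proof of Proposition \ref{PROP:Local}]
Consider the symmetric bilinear form
$B(g,f)=\ell_h\bigl((u_1g)(u_2f)\bigr)$ on $\cP_k$. The product $u_1u_2$
vanishes on $Z_{2n}\setminus S$ and equals $2n/(s\,\omega'(s))$ at $s\in S$.
So \eqref{EQ:Fourier} gives
\[
B(g,f)=\sum_{s\in S}\frac{\phi_h(s)g(s)f(s)}{\omega'(s)} .
\]
In a basis of $\cP_k$ which is orthonormal for $\|\cdot\|_S$, the matrix of
$B$ is $T_2^TH(h)T_1$. Here $T_j$ represents the map
$g\mapsto u_jg\in\cP_{n-1}$. By Proposition \ref{PROP:Split}, the smallest
singular value $\sigma$ of this $(k+1)\times(k+1)$ matrix satisfies
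\[
\sigma\le\|T_1\|_2\|T_2\|_2\,\sigma_{k+1}(H(h))\le\delta .
\]

By Takagi's theorem, there is a nonzero $g\in\cP_k$ such that
$B(g,f)=\sigma\sum_sf(s)\overline{g(s)}/|\omega'(s)|$ for all $f\in\cP_k$.
That is,
\[
\sum_{s\in S}\frac{f(s)}{\omega'(s)}
\left(\phi_h(s)g(s)-\sigma\frac{\omega'(s)}{|\omega'(s)|}\overline{g(s)}\right)=0
\qquad\text{for all }f\in\cP_k .
\]
The divided difference $\sum_sq(s)/\omega'(s)$ vanishes for $q\in\cP_{2k}$.
Thus the annihilator of $\cP_k$ in $\C^S$ under this pairing contains $\cP_k$,
and by dimension it equals $\cP_k$. The expression in parentheses is therefore
$p(s)$ for some $p\in\cP_k$. Consequently $|\phi_hg-p|=\sigma|g|$ on $S$.
\end{proof}

\subsection{Proofs for Section \ref{SEC:Exist}}

\begin{proof}[Proof of Theorem \ref{THM:AAK}]
We may assume $H\neq0$. Write $H=H(h)$ with $h_{2n-1}=0$. Take $m=2n$, $k'=k$
and $\phi=\phi_h$, normalized as in Section \ref{SEC:Setup}. Let $\delta$ be
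as in Proposition \ref{PROP:Local}. By Propositions \ref{PROP:Local} and
\ref{PROP:Skeleton}, there is a $\Gamma\delta$--admissible matrix, where
$\Gamma=2(k+1)^{3/2}$. The matrix $vv^*$ with $v=(1,0)$ is $1$--admissible, so
there is a $\min\{1,\Gamma\delta\}$--admissible matrix. For each
$0<\varepsilon\le1$, Lemma \ref{LEM:Reg} now gives $X'\succ0$ with
\begin{equation}\label{EQ:Comparator}
F_\infty(X')\le\Gamma^2\delta^2+\varepsilon^2,\qquad
\kappa(X')\le\kappa_\varepsilon .
\end{equation}
By Lemma \ref{LEM:Round}(i), there are $g,p\in\cP_k$, with $g$ nonzero on
$Z_m$, such that
\[
\max_{Z_m}|\phi-p/g|\le c\,(k+1)^{3/2}(\Gamma\delta+\varepsilon).
\]
Define $\wh h$ by $\phi_{\wh h}=p/g$. By Proposition \ref{PROP:Dict}, the
matrix $H(\wh h)$ has rank at most $k$, and $\|H-H(\wh h)\|_2$ obeys the same
bound. We have
$(k+1)^{3/2}\,\Gamma\delta\le c(k+1)^4\log(2n)\sigma_{k+1}(H)$. The Hankel
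matrices of rank at most $k$ form a closed set, so we may let
$\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:Norms}]
Write $H-\wh H=(H-H_k)+(H_k-\wh H)$. The second term has rank at most $2k$,
and its spectral norm is at most $\sigma_{k+1}(H)+\|H-\wh H\|_2$. Its Schatten
$p$--norm is at most $(2k)^{1/p}$ times its spectral norm, which gives the
first inequality. For a general norm the factor is at most $2k$. The second
inequality then follows from $\sigma_{k+1}(H)\le\|H-H_k\|\le\|E\|$.
\end{proof}

\subsection{Proofs for Section \ref{SEC:Computed}}

In both proofs we take $\varepsilon=\eta/(c\,m^3)$ with $c$ large, and we let
$N$ be the least integer above $6d\log\kappa_\varepsilon$. Then
$N=O(k^2\log m+k\log(1/\eta))$. One step of \eqref{EQ:Iter} costs $O(md^2)$
operations, and the two Fourier transforms cost $O(m\log m)$. This gives the
stated operation counts.

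\begin{proof}[Proof of Theorem \ref{THM:Alg}]
Choose $h$, $m$ and $k'$ as in the proof of Theorem \ref{THM:AAK}. By
\eqref{EQ:Comparator} and Lemma \ref{LEM:Iter}, the selected iterate has
$F_\infty(X)\le2d(\Gamma^2\delta^2+\varepsilon^2)$. Lemma \ref{LEM:Round}(i)
and Proposition \ref{PROP:Dict} give the rank bound and, with probability at
least $5/8$,
\[
\|H-\wh H\|_2\le c\,k^2(\Gamma\delta+\varepsilon).
\]
Finally, $1=\max|\phi|\le\sum_t|h_t|\le m\|H\|_2$. So the term containing
$\varepsilon$ is at most $\eta\|H\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:LS}]
Take $k'=k-1$, and let $x\in\cE_k$ be a minimizer. By Proposition
\ref{PROP:Dict}(i), there is a nonzero pair $v_0=(g_0,p_0)$ with
$g_0\phi_x=p_0$ on $Z_m$. Thus $v_0v_0^*$ is $\delta$--admissible for
$\delta_\zeta=|\phi_h(\zeta)-\phi_x(\zeta)|$. Since $0\in\cE_k$,
\[
\sum_\zeta\delta_\zeta^2=m\|h-x\|_2^2\le m\|h\|_2^2\le m .
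\]
Lemmas \ref{LEM:Reg} and \ref{LEM:Iter} therefore apply, and they give
$F_2(X)\le2dm(\|h-x\|_2^2+\varepsilon^2)$. By Lemma \ref{LEM:Round}(ii) and
\eqref{EQ:Fourier}, with probability at least $5/8$,
\[
\|h-\wh h\|_2^2\le c\,k\log(2k)\bigl(\|h-x\|_2^2+\varepsilon^2\bigr).
\]
The normalization implies $\|h\|_2^2\ge1/m$, which takes care of the term
containing $\varepsilon$. By Proposition \ref{PROP:Dict}(i), $\wh h$ satisfies
the recurrence defined by $g$. Since $X\succ0$, the polynomial $g$ almost
surely has $k$ distinct roots. Hence $\wh h$ is a sum of at most $k$
exponentials.
\end{proof}

\section{Can the factor be a constant?}\label{SEC:Lower}

In view of the infinite case, one might hope that Theorem \ref{THM:AAK} holds
with an absolute constant. It does not.

\begin{theorem}\label{THM:Lower}
Let $k\ge2$ be even and $n=k+2$. There is a real $n\times n$ Hankel matrix $H$
with $\sigma_{k+1}(H)>0$ such that every complex Hankel matrix $\wh H$ of rank
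at most $k$ satisfies
\[
\|H-\wh H\|_2\ge\frac{k+4}{5}\,\sigma_{k+1}(H).
\]
\end{theorem}

\begin{proof}
We specify Hankel matrices by their functionals on $\cP_{2n-2}$. Let
\[
g(z)=\sum_{j=0}^{k/2}\sin\left(\frac{2\pi(j+1)}{k+4}\right)z^{2j}.
\]
Its nonzero coefficients form the lowest eigenvector of the second difference
matrix of size $k/2+1$. Therefore
\begin{equation}\label{EQ:Sine}
\|(z^2-1)g\|_2=2\sin\left(\frac{\pi}{k+4}\right)\|g\|_2 .
\end{equation}
Let $H_0$ correspond to the functional which sends $f$ to the coefficient of
$z^{k-1}$ in $f\bmod g$. The leading $k\times k$ block of $H_0$ is
anti-triangular and nonsingular. So $H_0$ has rank $k$, and its nullspace is
spanned by the orthogonal vectors $g$ and $zg$. Let $E$ be a real Hankel
matrix whose functional takes the values $-\|g\|_2^2$, $0$, $\|g\|_2^2$ at
$g^2$, $zg^2$, $z^2g^2$, respectively. We take $H=\lambda H_0+E$ with
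$\lambda$ large.

Use a real orthonormal basis ending with $g/\|g\|_2$ and $zg/\|g\|_2$. In this
basis, $H_0=\operatorname{diag}(D,0)$ with $D$ invertible, and the trailing
block of $E$ is $E_{22}=\operatorname{diag}(-1,1)$. For bounded $M$, the Schur
complement of the leading block of $\lambda H_0+M$ is $M_{22}+O(1/\lambda)$.
Taking $M=E$ shows that $\sigma_{k+1}(H)\le1+O(1/\lambda)$.

Suppose that, along a sequence $\lambda\to\infty$, there are bounded Hankel
matrices $E_\lambda$ with $\rank(H-E_\lambda)\le k$. Then the Schur complement
for $M=E-E_\lambda$ vanishes. So any limit point $E'$ of the $E_\lambda$ has
$E'_{22}=E_{22}$, and its functional $\ell'$ satisfies
$\ell'((z^2-1)g^2)=2\|g\|_2^2$. Write $(z^2-1)g=\alpha+zq$, where $\alpha$ is
a constant and $q\in\cP_{n-1}$. Then $(z^2-1)g^2=\alpha g+(zg)q$, and so
\[
2\|g\|_2^2\le\|E'\|_2\|g\|_2\bigl(|\alpha|+\|q\|_2\bigr)
\le\sqrt2\,\|E'\|_2\|g\|_2\|(z^2-1)g\|_2 .
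\]
By \eqref{EQ:Sine}, $\|E'\|_2\ge(k+4)/(\sqrt2\pi)$. The distance from $H$ to
the Hankel matrices of rank at most $k$ thus has limit inferior at least
$(k+4)/(\sqrt2\pi)$. In particular, $\rank(H)>k$ for large $\lambda$. Since
$\sqrt2\pi<5$, the theorem follows.
\end{proof}

In this example $H-H_k$ has rank at most two. The same lower bound therefore
holds in every unitarily invariant norm, with $10$ in place of $5$.

\section{Conclusion and Final Comments}\label{SEC:Conclusion}

We have shown that the distance from a square Hankel matrix to the Hankel
matrices of rank $k$ is governed by $\sigma_{k+1}$ alone, up to a factor
polynomial in $k$ and logarithmic in $n$. The polynomial loss is unavoidable.
The estimate is free of condition numbers for the same reason as the CUR
estimates of \cite{HH}: a maximal volume skeleton carries an error bound to
all rows, however ill-conditioned the matrix is.

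Some questions remain. The best exponent of $k$ lies between $1$ and $4$, and
we do not know whether the factor $\log(2n)$ is needed. For real data we
obtain a real approximant only at rank $2k$. We have not analyzed the
algorithm in floating point arithmetic, and we report no numerical
experiments.

\appendix

\section{Proof of Proposition \ref{PROP:Split}}\label{APP:Split}

If $k=n-1$, then $u_1=u_2=1$ and $\|g\|_S=\|g\|_2$. So assume $k\le n-2$. By
symmetry it suffices to treat $j=1$. Put
\[
\Psi=u_1/u_2,\qquad r=1-1/n\ge1/2,\qquad K=600(k+1).
\]

\medskip
\noindent\emph{Step 1: $|\Psi(z)|\le K$ for $|z|=r$.}
Measure angles from $\arg z$, and let $G(\theta)=\log|r-e^{i\theta}|$. Then
\[
G'(\theta)=\frac{r\sin\theta}{(1-r)^2+4r\sin^2(\theta/2)}
=\operatorname{Im}\frac1{1-re^{i\theta}} .
\]
The point $1/(1-re^{i\theta})$ runs once around a circle of radius
$r/(1-r^2)\le n/2$ centered on the real axis. From the two expressions we get
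\[
\int_{-\pi}^{\pi}|G''|\,d\theta\le2n,\qquad
|G'(\theta)|\le\min\{n,1/|\theta|\}\quad(|\theta|\le\pi).
\]

The points of $Z_{2n}\setminus S$ cut the circle into arcs. The zeros of $u_1$
and $u_2$ alternate, so $\log|\Psi(z)|=\frac12\int\chi G'\,d\theta$, where
$\chi=\pm1$ alternates from arc to arc. Call an arc short if its length is
$\pi/n$, and long otherwise. There are between $1$ and $2k+2$ long arcs, and
their total length is at most $2(2k+2)\pi/n$. They divide the short arcs into
at most $2k+2$ runs. Pair up consecutive short arcs within each run, leaving
at most one arc of each run unpaired.

A pair occupying an interval $J$ contributes at most $\frac\pi n\int_J|G''|$
to $|\int\chi G'|$. So the pairs contribute at most $2\pi$ in total. The
remaining arcs have total length at most $6(k+1)\pi/n$, so they contribute at
most
\[
2\int_0^{3(k+1)\pi/n}\min\{n,1/\theta\}\,d\theta=2+2\log(3\pi(k+1)).
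\]
Hence $|\Psi(z)|\le3\pi e^{\pi+1}(k+1)\le K$.

\medskip
\noindent\emph{Step 2: values and residues of $\Psi$ on the grid.}
On the unit circle, $\Psi$ is a constant multiple of a quotient of products of
sines. So $\tau\Psi$ is purely imaginary there for some $|\tau|=1$. Its
partial fraction expansion therefore has the form
\[
\tau\Psi(z)=i\alpha+\sum_{u_2(\zeta)=0}\mu_\zeta\,\frac{\zeta+z}{\zeta-z}
\]
with $\alpha$ and $\mu_\zeta$ real. There is exactly one simple zero between
consecutive poles, so all $\mu_\zeta$ have the same sign. Replacing $\tau$ by
$-\tau$ if necessary, we take them positive. Taking real parts and using
Step 1,
\begin{equation}\label{EQ:Poisson}
\sum_{u_2(\zeta)=0}\mu_\zeta\,\frac{1-r^2}{|\zeta-z|^2}\le K
\qquad\text{for }|z|=r .
\end{equation}
The choice $z=r\zeta$ gives $\mu_\zeta\le K/n$. Thus at each zero $\zeta$ of
$u_2$,
\begin{equation}\label{EQ:Residue}
|u_1(\zeta)/u_2'(\zeta)|=2\mu_\zeta\le2K/n .
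\end{equation}
Now let $s\in S$. Each pole $\zeta$ has $|\zeta-s|\ge2/n$, and so
$|\zeta-rs|\le\frac32|\zeta-s|$. By \eqref{EQ:Poisson},
\[
|\Psi(s)-\Psi(rs)|\le\sum_\zeta\frac{2(1-r)\mu_\zeta}{|\zeta-s||\zeta-rs|}
\le\frac{3K}{1+r}\le2K .
\]
Therefore $|\Psi(s)|\le3K$.

\medskip
\noindent\emph{Step 3: conclusion.}
We have $\|u_1g\|_2^2=\frac1{2n}\sum_{Z_{2n}}|u_1g|^2$, and only the points of
$S$ and the zeros of $u_2$ contribute. Differentiating
$\omega u_1u_2=z^{2n}-1$ shows that $|\omega'u_1u_2|=2n$ at the former and
$|\omega u_1u_2'|=2n$ at the latter. Using \eqref{EQ:Residue} and the bound on $|\Psi(s)|$, we obtain
\begin{align*}
\|u_1g\|_2^2
&=\sum_{s\in S}\frac{|g(s)|^2}{|\omega'(s)|}\,|\Psi(s)|
+\sum_{u_2(\zeta)=0}\frac{|g(\zeta)|^2}{|\omega(\zeta)|}
\left|\frac{u_1(\zeta)}{u_2'(\zeta)}\right|\\
&\le3K\|g\|_S^2+\frac{2K}{n}\sum_{\zeta\in Z_{2n}\setminus S}
\frac{|g(\zeta)|^2}{|\omega(\zeta)|}.
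\end{align*}
Since $\deg g^2<|S|$, Lagrange interpolation gives
\[
\frac{g(\zeta)^2}{\omega(\zeta)}
=\sum_{s\in S}\frac{g(s)^2}{\omega'(s)(\zeta-s)} .
\]
Also, for each $s\in S$,
\[
\sum_{\zeta\in Z_{2n}\setminus\{s\}}\frac1{|\zeta-s|}
\le2\sum_{j=1}^n\frac n{2j}\le n(1+\log n).
\]
Combining the last three displays yields
$\|u_1g\|_2^2\le K(5+2\log n)\|g\|_S^2$. \qed

\section{Table of Inequalities}\label{APP:Table}

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Error} ($k\geq1$) & \textbf{Compared with} & \textbf{Factor}\\
\hline\hline
$\|H-\wh H\|_2$, existence & $\sigma_{k+1}(H)$ & $O(k^4\log 2n)$\\ \hline
$\|H-\wh H\|_{S_p}$, existence & $\|H-H_k\|_{S_p}$ & $O(k^{4+1/p}\log 2n)$\\ \hline
$\|H-\wh H\|_2$, computed & $\sigma_{k+1}(H)$ & $O(k^{9/2}\log 2n)$\\ \hline
$\|H-\wh H\|_2$, worst case for $n=k+2$, $k$ even & $\sigma_{k+1}(H)$
& at least $(k+4)/5$\\ \hline
$\|h-\wh h\|_2$, computed & $\min_{x\in\cE_k}\|h-x\|_2$
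& $O(\sqrt{k\log 2k})$\\ \hline
\end{tabular}

\smallskip
Table 1: The bounds of this paper. The computed ones carry an additional term
$\eta\|H\|_2$ or $\eta\|h\|_2$, at a cost logarithmic in $1/\eta$.
\end{center}

\end{document}
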